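\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cn}{Conjecture}
\newtheorem{hyp}{Hypothesis}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{prop}{Proposition}

\newcommand{\A}{\mathbb{A}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\ZZ}{\mathfrak{Z}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\MM}{\mathfrak{M}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Un}{\mathrm{U}}
\newcommand{\Frob}{\mathrm{Frob}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
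\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Wh}{Wh}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Gal}{Gal}

\title{\bf The universal Emerton--Helm family and automorphic forms on $U(n)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G$ be a definite unitary group, $\m$ a maximal ideal of its $\ell$-adic Hecke algebra satisfying Taylor--Wiles hypotheses, and $\Sigma$ a finite set of split places prime to $\ell$. We show that the $\m$-part of the integral forms of infinite level at $\Sigma$ is the tensor product, over the local lifting ring, of the universal Emerton--Helm family with a module of Whittaker coinvariants. The places in $\Sigma$ need not be banal. The residual ramification there, the weight, and the level at $\ell$ are arbitrary. It follows that mod $\ell$ Hecke eigenspaces are purely local at $\Sigma$, up to multiplicity, and that completed homology factors in the same way. The result is unconditional for the unitary group of the standard Hermitian form. For division algebras we assume, following Sorensen, Ihara's lemma and multiplicity one.
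\end{abstract}

\section{Introduction}

Emerton \cite{Em} showed that the action of $\GL_2(\Q_p)$, $p\neq\ell$, on the completed $\ell$-adic cohomology of modular curves is governed by an interpolation of the local Langlands correspondence. Emerton and Helm \cite{EH} characterized such an interpolation $\tilde\pi(\cdot)$ for $\GL_n$, and Helm and Moss \cite{He,HM} proved that it exists. One expects it to govern automorphic forms in every rank. The categorical conjectures of \cite{Zh,EGH} suggest more precisely that these forms arise by base change from a single family over the local lifting ring.

Sorensen \cite[Theorem 1]{So} took a first step for the definite unitary groups $G=U(B,\star)$ of \cite{CHT}. He identified a localized space $H$ of forms of infinite level at $\Sigma$ with the family $\tilde\pi(\{r_{\m,\tilde v}\}_{v\in\Sigma})$ over the Hecke algebra. His places $v\in\Sigma$ are banal, $\m$ occurs in level one, and the weight is in the Fontaine--Laffaille range. He assumes multiplicity one, and the following conjecture of Clozel, Harris and Taylor (see Section 3 for the notation).

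\begin{cn}[Ihara's lemma]\label{ihara}
Let $\m$ be non-Eisenstein, and let $v\in T$ lie outside $S_\ell\cup S(B)$. For any level $U^v$ which is hyperspecial outside $T$, the irreducible $G(F_v^+)$-submodules of $S(U^v,k)_\m$ are generic.
\end{cn}

Since then Yang \cite{Ya} has proved the conjecture for generic $\m$ at banal places $v$ where $\bar r_\m$ is unramified with regular semisimple Frobenius, provided $F_v^+$ is a nontrivial unramified extension of $\Q_p$. Boyer \cite{Bo} approaches it through Harris--Taylor Shimura varieties, and under further hypotheses obtains an $R=\T$ theorem with one non-minimal banal place. For $n=2$, Chojecki and Sorensen \cite{CS} factor completed cohomology under restrictions at $\ell$.

\medskip

In this paper we prove the base change formula, with no restriction at $\Sigma$ and none on the weight. Our group is either $U(B,\star)$, or the unitary group $\Un_n$ of the form $\sum x_i\bar x_i$, for a CM extension $F/F^+$ as in 3.1. On the residual representation $\bar r=\bar r_\m:\Gamma_F\to\GL_n(k)$ we impose the following. Here $\bar\epsilon$ is the mod $\ell$ cyclotomic character.

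\begin{hyp}\label{tw}
\begin{itemize}
\item[(a)] $\ell$ is odd, and $\zeta_\ell\notin F$.
\item[(b)] $\bar r(\Gamma_{F(\zeta_\ell)})$ is adequate in the sense of \cite[Definition 2.3]{Th}.
\item[(c)] For some $\gamma\in\Gamma_F$, the eigenvalues $\alpha_1,\dots,\alpha_n$ of $\bar r(\gamma)$ satisfy $\alpha_i\neq\bar\epsilon(\gamma)\alpha_j$ for all $i\neq j$.
\end{itemize}
\end{hyp}

Condition (b) takes the place of the bigness assumed in \cite{So}. For $\ell\geq2(n+1)$ it just means irreducibility. Condition (c) holds for a Frobenius element at one of the auxiliary places $S_a$ of \cite[4.2]{So}. It also holds if $\zeta_\ell\notin\bar F^{\ker\ad\bar r}$.

For $v\in\Sigma$, let $R_v$ be the universal lifting ring of $\bar r|_{\Gamma_{F_{\tilde v}}}$, and let $\VV_v$ be the Emerton--Helm family of the universal lift. Put
$$
R=\widehat{\bigotimes}_{v\in\Sigma}R_v,\qquad \VV={\bigotimes}_{v\in\Sigma}(\VV_v\otimes_{R_v}R),
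$$
the second product being taken over $R$. These objects are purely local. For a coefficient system $\sigma$, possibly with torsion, let $H(\sigma)=S(U^\Sigma,\sigma)_\m$. Let $X(\sigma)$ be its module of Whittaker coinvariants at $\Sigma$. The ring $R$ acts on both through the Hecke algebra.

\begin{thm}\label{main}
Let $G$ and $U$ be as in 3.1 and 3.2, and assume Hypothesis \ref{tw}. If $G=\Un_n$, assume nothing more. If $G=U(B,\star)$, assume Conjecture \ref{ihara} at the places of $\Sigma$, and multiplicity one (Hypothesis \ref{mult}). Then for every coefficient system $\sigma$ there is a natural Hecke- and $G(F_\Sigma^+)$-equivariant isomorphism
$$
\VV\otimes_RX(\sigma)\overset{\sim}{\longrightarrow}H(\sigma),
$$
and $\Tor_i^R(\VV,X(\sigma))=0$ for all $i>0$.
\end{thm}

No torsion-free quotient is taken on the left. Surjectivity is a restatement of Ihara's lemma, and the main point is injectivity. For example, let $\Sigma=\{v\}$ be banal and $\bar r$ unramified at $v$. Then injectivity shows that $H(\sigma)\neq0$ implies $H(\sigma)^{U_v}\neq0$, which is level lowering in every weight. In Section 6 we draw three consequences.

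\begin{itemize}
\item In Fontaine--Laffaille weight we get $R=\T$ and Sorensen's isomorphism for arbitrary $\Sigma$. The passage to the torsion-free quotient in his theorem turns out to be unnecessary.
\item For every $\sigma$, the representation $H(\sigma)/\m H(\sigma)$ is a direct sum of copies of $\bigotimes_v(\VV_v\otimes_{R_v}k)$.
\item Completed homology is the tensor product of $\VV$ with its Whittaker coinvariants.
\end{itemize}

We do not prove Conjecture \ref{ihara} for division algebras. Nor do we know whether the theorem holds for all non-Eisenstein $\m$.

\medskip

Here is an outline of the proof. We patch the whole $G(F_\Sigma^+)$-representation, and let $N$ be the Whittaker module of the result. Theorem \ref{free} splits off from $N$ a free summand, whose rank is the rank of $N$ on the minimally ramified component. It plays the role of the numerical criteria of Diamond \cite{Di} and Iyengar--Khare--Manning \cite{IKM}, but it needs no computation of congruence modules. This is why any ramification can be allowed. After a solvable base change, we apply Taylor's comparison of two Iwahori types \cite{Ta} to the complementary summand. Together with the lifting method of Khare--Wintenberger \cite{KW} and multiplicity one, this shows that the complement is zero. A d\'evissage then passes from algebraic weights to all $\sigma$.

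For $\Un_n$ we also have to supply Ihara's lemma, which we do in 4.1. We use Poincar\'e series on $\Un_{n+1}$, in the spirit of Burger--Sarnak \cite{BS} and Prasad \cite{Pr}, and patch them. Patching was used in a different way for Ihara's lemma on Shimura curves by Manning and Shotton \cite{MS}. Forcing a large image by local conditions is an idea we take from \cite{KLS}.

\section{Local preliminaries}

Throughout, $k=\bar\F_\ell$, and $\OO$ is the ring of integers of a finite extension $K$ of $W(k)[1/\ell]$, with maximal ideal $\lambda$. Theorem \ref{main} may be checked after enlarging $K$. We therefore assume that the components of our lifting rings are geometrically irreducible. The components of a completed tensor product are then the products of components \cite[Lemma 3.3]{BGHT}. Results stated in the literature for finite residue fields, such as patching, are applied over a finite extension of $\Z_\ell$ and followed by a completed extension of scalars.

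\subsection{The universal family}

Let $L/\Q_p$ be finite, $p\neq\ell$. The parameter of a representation $\pi$ of $\GL_n(L)$ is $\mathrm{rec}(\pi\otimes|\det|^{(1-n)/2})$, and we normalize $\tilde\pi(\cdot)$ accordingly. Let $\ZZ$ be the Bernstein center of the category of smooth $\OO[\GL_n(L)]$-modules. We write $\ind$ for compact induction. We use the following facts.

\begin{itemize}
\item[(L1)] Let $e\in\ZZ$ be the idempotent of a block, and let $\WW$ be the $e$-part of the Gelfand--Graev representation. Then $\WW$ is finitely generated, projective, and admissible over $e\ZZ=\End(\WW)$. On this block $\Hom(\WW,-)$ is the top derivative $(-)^{(n)}$. Two irreducible $k$-representations have the same $\ZZ$-character exactly when they have the same supercuspidal support. See \cite[Theorem 2.2, \S3, \S5]{He}.
\item[(L2)] The local Langlands correspondence identifies $\ZZ$ with the ring of conjugation invariant functions on the space of parameters \cite{HM}. In particular, $\ZZ$ maps through a single block to the universal lifting ring $R_{\bar\rho}$ of any $\bar\rho:\Gamma_L\to\GL_n(k)$.
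\item[(L3)] $R_{\bar\rho}$ is a reduced complete intersection, flat of relative dimension $n^2$ over $\OO$ \cite[Theorem 2.5]{Sh}. The family $\tilde\pi(\rho^\square)$ of the universal lift is a torsion-free quotient of $\WW\otimes_\ZZ R_{\bar\rho}$ with the same top derivative, namely $R_{\bar\rho}$ (\cite[\S7]{He}, \cite{HM}). Its fiber at a minimal prime $\p$ is the absolutely irreducible generic representation with parameter $\rho^\square\otimes\kappa(\p)$. (At a generic point the segments are unlinked, since they can be twisted independently.)
\end{itemize}

Now take finitely many pairs $(L_v,\bar\rho_v)$, $v\in\Sigma$. Put $G_\Sigma=\prod\GL_n(L_v)$ and $U_\Sigma=\prod\GL_n(\OO_{L_v})$. The letter $J$ denotes an open normal subgroup of $U_\Sigma$ of pro-order prime to $\ell$. Define $R$ and $\VV$ as in the introduction, and let $\ZZ$ and $\WW$ be the tensor products of the local objects. Then $R$ is a reduced $\OO$-flat complete intersection. Each $\VV^J$ embeds in a finite free $R$-module, because this holds for the factors and the factors are $\OO$-flat.

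Set $\Wh(V)=\Hom_{G_\Sigma}(\WW,V)$. This functor is exact and commutes with tensor products over coefficient rings. Moreover $\Wh(\VV)=R$. Call $V$ \emph{degenerate} if $\Wh(V)=0$. Call a smooth $R[G_\Sigma]$-module \emph{compatible} if $\ZZ$ acts on it through $\ZZ\to R$. A compatible admissible $k$-representation lies in one block, so it has finite length.

\begin{lem}\label{eval}
Let $V$ be compatible, with no nonzero degenerate submodule. Then the evaluation map $\WW\otimes_\ZZ\Wh(V)\to V$ factors through a map
$$\beta:\VV\otimes_R\Wh(V)\longrightarrow V,$$
which is natural in $V$ and has degenerate kernel and cokernel.
\end{lem}

\begin{proof}
The kernel of $\WW\otimes_\ZZ R\to\VV$ is degenerate, so every map to $V$ kills it. Also $\Wh(\beta)$ is the identity.
\end{proof}

\subsection{A type for the minimal component}

If $\tau$ is a smooth representation of $U_\Sigma$ on a finite free $\OO$-module, we write $V(\tau)=\Hom_{U_\Sigma}(\tau,V)$.

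\begin{lem}\label{type}
There are a minimal prime $I\subset R$ and such a $\tau$ with the following properties. The ring $R/I$ is a power series ring over $\OO$. The module $\VV(\tau)$ has rank one at $I$, and rank zero at every other minimal prime.
\end{lem}

\begin{proof}
It is enough to treat one place. Let $P$ be the kernel of the projection from the inertia group $I_L$ to $\Z_\ell$. We recall \cite[2.4.4]{CHT}. Each irreducible representation $\theta$ of $P$ extends to its stabilizer $I_\theta\subset I_L$, and any lift $\rho$ satisfies
$$\rho|_{I_L}={\bigoplus}_{[\theta]}\Ind_{I_\theta}^{I_L}(\theta\otimes\rho_\theta),\qquad \rho_\theta=\Hom_P(\theta,\rho).$$
Let $s_\theta$ generate $I_\theta/P\simeq\Z_\ell$. The lift is minimally ramified if, on each $\rho_\theta$, the kernels of the powers of $s_\theta-1$ commute with reduction to $k$. These lifts are classified by a quotient $R/I$, which is a power series ring in $n^2$ variables. Thus $I$ is a minimal prime.

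Let $\tau$ be a lattice in the Schneider--Zink type attached to the restriction of $\rho^\square\otimes\kappa(I)$ to inertia (\cite{SZ}; see \cite[\S3]{Sh}). It occurs exactly once in any irreducible generic representation of that inertial type. If it occurs in an irreducible generic representation, then the parameter has the same semisimplification on inertia, and its monodromy is no larger in the dominance order on each isotypic part.

Suppose $\tau$ occurs in $\VV_\p$. Then over $R/\p$ each $s_\theta$ is unipotent, and the generic rank of $(s_\theta-1)^i$ is at most its rank over $R/I$. The latter is its rank over $k$. A matrix over a local domain whose generic rank is at most its residual rank has free cokernel. So $\rho^\square$ is minimally ramified modulo $\p$, and $\p=I$.
\end{proof}

\subsection{A freeness criterion}

Let $A=R[[t_1,\dots,t_b]]$. This is a reduced Gorenstein ring. Its minimal primes are the $\p A$, for $\p\subset R$ minimal. Let $S$ be a power series ring over $\OO$ with $\dim S=\dim A$. Let $R_\infty$ be a local ring with local maps from $S$ and from $A$, and assume it is finite over $A$. An $R_\infty$-module which is finite over $S$ has the same depth over all three rings. Hence it is $S$-free if and only if it is maximal Cohen--Macaulay (MCM) over $A$. We count the zero module as MCM.

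\begin{thm}\label{free}
Let $M$ be a compatible smooth $R_\infty[G_\Sigma]$-module such that
\begin{itemize}
\item[(i)] $M^J$ is finite projective over $S[U_\Sigma/J]$ for every $J$;
\item[(ii)] all irreducible submodules and quotients of $\bar M=M/\m_SM$ are generic.
\end{itemize}
Put $N=\Wh(M)$. Let $\mu(\p)$ be its rank at $\p A$, and let $\mu_0=\mu(I)$. Then there are decompositions, over $A$ and $A[G_\Sigma]$ respectively,
$$
N\simeq A^{\mu_0}\oplus N_1,\qquad M\simeq(\VV\otimes_RA)^{\mu_0}\oplus M_1,
$$
where $M_1$ is the maximal $A$-torsion-free quotient of $\VV\otimes_RN_1$. In particular, if $\mu(\p)$ is independent of $\p$, then $N$ is free over $A$, and $\beta:\VV\otimes_RN\to M$ is an isomorphism.
\end{thm}

\begin{proof}
\emph{Step 1.} As $\WW$ is finitely generated and projective, $N$ is a summand of some $(M^J)^r$. Hence it is MCM. The $\m_S$-adic filtration of $M$ is separated, and its graded pieces are sums of copies of $\bar M$. By (ii), $M$ has no nonzero degenerate submodule, so $\beta$ is defined. Modulo $\m_S$, the cokernel of $\beta$ is a degenerate quotient of $\bar M$, hence zero. By Nakayama's lemma, $\beta$ is onto.

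At $\p A$ the source of $\beta$ is a sum of irreducible generic representations, so $\ker\beta$ vanishes there. Since $M$ is torsion-free, it is the maximal torsion-free quotient of $\VV\otimes_RN$. The module $\VV\otimes_RA$ is torsion-free, and an MCM module of rank zero on all components vanishes. It therefore remains only to split off $A^{\mu_0}$ from $N$. We may assume $\mu_0>0$.

\emph{Step 2.} Take $\tau$ as in Lemma \ref{type}, and $J$ acting trivially on it. The module $\Hom_\OO(\tau,M^J)$ is projective over $S[U_\Sigma/J]$. So its module of invariants $M(\tau)$ is $S$-free, is the image of the norm map, and reduces to $\bar M(\tau)$. Being MCM and supported on $V(IA)$, it is a module over the regular ring $A_0=A/IA$. It is therefore free over $A_0$, of rank $\mu_0$.

Applying the norm to the surjection $\Hom_\OO(\tau,\VV^J)\otimes_RN\to\Hom_\OO(\tau,M^J)$, we see that
$$\VV(\tau)\otimes_RN\longrightarrow M(\tau)$$
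is onto. Choose an $R$-linear surjection $M(\tau)\to A_0\to R/I$. Some pure tensor maps to a unit, so there is a surjection $\VV(\tau)\to R/I$. By Lemma \ref{type} and torsion-freeness it is an isomorphism. Let $\phi_0$ generate $\VV(\tau)$. Then
$$a:N\longrightarrow M(\tau),\qquad x\longmapsto\beta(\phi_0\otimes x),$$
is surjective.

\emph{Step 3.} Precomposition with a map $\xi:\WW\to\ind_{U_\Sigma}^{G_\Sigma}\tau$ gives a natural transformation $b_\xi:V(\tau)\to\Wh(V)$. Put $c_\xi=b_\xi(\phi_0)\in\Wh(\VV)=R$. Then $Ic_\xi=0$, and by naturality $b_\xi\circ a$ is multiplication by $c_\xi$ on $N$.

Let $\phi\in\bar M(\tau)$ be nonzero. By (ii), the image of $\phi:\ind\tau\to\bar M$ is not degenerate. Since $\WW$ is projective, $b_\xi(\phi)\neq0$ for some $\xi$. So finitely many $b_\xi$ give a map $b:M(\tau)\to N^r$ which is injective modulo $\m_S$. Thus $b$ is injective with MCM cokernel.

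\emph{Step 4.} By prime avoidance, there is a system of parameters $\underline u$ of $A$ which lifts a regular system of parameters of $A_0$. We denote reduction modulo $\underline u$ by a prime. The ring $A'$ is Artinian and Gorenstein, with socle $k\delta$, say. Since $I$ generates its maximal ideal, each $c_\xi'$ lies in $k\delta$.

The map $a'$ is onto $M(\tau)'=k^{\mu_0}$. The map $b'$ is injective, because $\underline u$ is regular on the cokernel of $b$. So $b'a'$ has image of length $\mu_0$. Its components are multiples of $\delta$, whence $\dim_k\delta N'\geq\mu_0$. Choose $x_1,\dots,x_{\mu_0}\in N$ with the $\delta x_i'$ linearly independent. The resulting map $A^{\mu_0}\to N$ is injective modulo $\underline u$, as one sees on the socle. Since $\underline u$ is regular on both sides, the map is injective with MCM cokernel $N_1$. Finally $\Ext^1_A(N_1,A)=0$, because $A$ is Gorenstein.
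\end{proof}

\subsection{Inducing from $\GL_n$ to $\GL_{n+1}$}

This subsection is used only in 4.1. Put $m=n+1$, and embed $\GL_n(L)$ in $\GL_m(L)$ by $g\mapsto\mathrm{diag}(g,1)$. Let $\ZZ$ now be the center for $\GL_m(L)$. Fix a Frobenius element $\phi$ corresponding to a uniformizer $\varpi$. By (L2), the functions
$$
\rho\longmapsto\det\big(c-\wedge^j\rho(\phi)\big),\qquad c\in k^\times,\quad 1\leq j\leq n,
$$
lie in $\ZZ/\lambda$. Let $\mathcal Z$ be the multiplicative set they generate.

\begin{lem}\label{branch}
Let $\pi$ be an irreducible $k$-representation of $\GL_n(L)$, and put $\II(\pi)=\ind_{\GL_n(L)}^{\GL_m(L)}\pi$.
\begin{itemize}
\item[(1)] If $\pi$ is generic, every supercuspidal $k$-representation is a quotient of $\II(\pi)$.
\item[(2)] If $\pi$ is not generic, each vector of $\II(\pi)$ is killed by an element of $\mathcal Z$.
\item[(3)] For any $\bar\rho:\Gamma_L\to\GL_m(k)$, no element of $\mathcal Z$ lies in a minimal prime of $R_{\bar\rho}/\lambda$.
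\end{itemize}
\end{lem}

\begin{proof}
For a smooth $k$-representation $V$ of $\GL_m(L)$, the space $\Hom(\II(\pi),V^\vee)$ is dual to the coinvariants $(V\otimes\pi)_{\GL_n}$. Filter $V$ by its Bernstein--Zelevinsky filtration \cite[III.1]{Vi}. Up to a twist by a power of $|\det|$, the graded piece built from the derivative $V^{(m-j)}$ contributes
\begin{equation}\label{bz}
\big(V^{(m-j)}\otimes\pi^{(n-j)}\big)_{\GL_j},\qquad 0\leq j\leq n.
\end{equation}
If $V$ is supercuspidal, only $j=0$ occurs. This gives (1).

Let $\zeta_j=\mathrm{diag}(\varpi1_j,1_{m-j})$. On the Jacquet module of any smooth representation, for the parabolic of type $(j,m-j)$, the operator $\zeta_j$ is a root of $\det(X-c_j\wedge^j\rho(\phi))\in\ZZ[X]$. Here $c_j$ is a fixed power of $q_L^{1/2}$. In characteristic zero this is the compatibility of the Bernstein center with Jacquet functors. It follows for projective $\OO[\GL_m(L)]$-modules, whose Jacquet modules are torsion-free, and so for all modules.

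Suppose $\mathcal Z$ acts invertibly on $V$. Then $\zeta_j-c$ is invertible on $V^{(m-j)}$, for all $c\in k$ and $j\geq1$. On the other hand, $\pi^{(n-j)}$ has finite length, so $\zeta_j\otimes1$ satisfies a nonzero polynomial over $k$ on (\ref{bz}). Thus (\ref{bz}) vanishes for $j\geq1$. If $\pi$ is not generic, it vanishes for $j=0$ too, and $\Hom(\II(\pi),V^\vee)=0$. Passing to contragredients permutes $\mathcal Z$ up to units, so we may take $V=(\II(\pi)[\mathcal Z^{-1}])^\vee$. Since $\II(\pi)[\mathcal Z^{-1}]$ embeds in $V^\vee$, we get (2).

Let $\p$ be a minimal prime of $R_{\bar\rho}/\lambda$, with quotient $D$. Twisting by the unramified character $\phi\mapsto1+t$ gives a map $R_{\bar\rho}/\lambda\to D[[t]]$. Its kernel is a prime contained in $\p$, so it equals $\p$. The image of a generator of $\mathcal Z$ is $\det(c-(1+t)^j\wedge^j\rho(\phi))$, a nonzero polynomial in $t$. This proves (3).
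\end{proof}

\section{The global setup}

\subsection{The unitary groups}

Let $F/F^+$ be a CM extension, unramified at all finite places, in which the places $S_\ell$ above $\ell$ split. For each split place $x$ we fix a place $\tilde x$ of $F$ above it. We consider two kinds of groups $G/F^+$, in $n\geq2$ variables. Both are compact at infinity.

\begin{itemize}
\item $G=\Un_n$ is the group scheme over $\OO_{F^+}$ defined by ${}^t\bar gg=1$. Here we put $S(B)=\varnothing$.
\item $G=U(B,\star)$ is as in \cite[3.3]{CHT} and \cite[3.1]{So}. It is the unit group of a division algebra at the places of a finite set $S(B)$ of split places prime to $\ell$, and it is quasi-split at the other finite places.
\end{itemize}

For split $x\notin S(B)$ we identify $G(F_x^+)$ with $\GL_n(F_{\tilde x})$.

\subsection{Modular forms}

Let $T\supset S_\ell\cup S(B)$ be a finite set of split places, and let $\Sigma\subset T\setminus(S_\ell\cup S(B))$. Let $U=\prod U_x$ be a compact open subgroup of $G(\A^\infty_{F^+})$ of the following form. At inert $x$ it is hyperspecial, and equal to $G(\OO_{F_x^+})$ if $G=\Un_n$. At split $x$ it is contained in $G(\OO_{F_x^+})$, with equality if $x\notin T$ or $x\in\Sigma\cup S_\ell$. We assume that $U$ is \emph{small}: the finite groups $G(F^+)\cap gUg^{-1}$ have order prime to $\ell$. This is automatic if there is one banal split place outside $S_\ell\cup S(B)$, as in \cite{So}.

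A \emph{coefficient system} $\sigma$ is a finitely generated $\OO$-module with a $\lambda$-adically continuous action of $U_{T\setminus\Sigma}$. Deeper level at $\ell$ is included, by taking $\sigma$ induced. We call $\sigma$ \emph{classical} if $\sigma=\xi_a\otimes\sigma_{sm}$, where $\xi_a$ is a lattice in the algebraic representation of weight $a$, and $\sigma_{sm}$ is smooth and $\OO$-free. We call it \emph{crystalline} if moreover $U_{S_\ell}$ acts trivially on $\sigma_{sm}$.

Let $S(U^\Sigma,\sigma)$ be the module of $G_\Sigma$-smooth functions
$$f:G(F^+)\backslash G(\A^\infty_{F^+})\to\sigma,\qquad f(gu)=u^{-1}f(g)\quad(u\in U^\Sigma).$$
Let $\m$ be a maximal ideal, with residue field $k$, of the algebra of Hecke operators at the split places outside $T$. Put
$$H(\sigma)=S(U^\Sigma,\sigma)_\m,\qquad X(\sigma)=\Wh(H(\sigma)).$$
Since $U$ is small, both are exact in $\sigma$. For the same reason, $H(\sigma)^J$ is projective over $\OO[U_\Sigma/J]$ when $\sigma$ is $\OO$-free. If $\lambda\sigma=0$, the Petersson pairing identifies the smooth dual of $H(\sigma)$ with $S(U^\Sigma,\sigma^\vee)_{\m^\vee}$, where $\bar r_{\m^\vee}=\bar r_\m^\vee\otimes\bar\epsilon^{1-n}$.

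\subsection{Galois representations and multiplicities}

An automorphic representation $\pi$ of $G$ has a base change to $\GL_n(\A_F)$ and a Galois representation $r_\pi$ (\cite{La}, \cite[3.3]{CHT}, \cite[\S6]{Th}). At split places outside $S_\ell\cup S(B)$ they match up to semisimplification. If $r_\pi$ is irreducible, the base change is cuspidal, so its local components are generic, and full local-global compatibility holds, also at $\ell$ \cite{Ca}. We call a Galois representation \emph{automorphic} if it comes from a regular algebraic, conjugate self-dual, cuspidal representation $\Pi$ of $\GL_n(\A_F)$.

We use multiplicity one together with descent, in the following form.

\begin{hyp}\label{mult}
Let $\Pi$ be as above, unramified at the inert places and square-integrable at $S(B)$. Then exactly one automorphic $\pi$, counted with multiplicity, has base change $\Pi$ and satisfies $\pi_x^{U_x}\neq0$ at all inert $x$. At split $x$, $\pi_x$ is $\Pi_{\tilde x}$ or its Jacquet--Langlands transfer.
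\end{hyp}

For $G=\Un_n$ this is a theorem of Labesse \cite[Theorems 5.4 and 5.9]{La}.

Assume Hypothesis \ref{tw}. Let $R^{univ}$ classify the polarized deformations of $\bar r$, with multiplier $\epsilon^{1-n}\delta_{F/F^+}^n$, which are unramified outside $T$. A choice of universal lift gives a map $R\to R^{univ}$. The ring $R^{univ}$ is topologically generated by the coefficients of characteristic polynomials of Frobenius at split places. For classical $\sigma$ it acts on $H(\sigma)$, with these generators acting as Hecke operators \cite[3.4]{CHT}. By (L2) and local-global compatibility, $H(\sigma)$ is then compatible. Both statements extend to every $\sigma$, since each $\sigma/\lambda^i$ is a quotient of a classical system.

\subsection{Patching}

Let $\sigma$ be crystalline of weight $a$, with $H(\sigma)\neq0$. For $x\in T\setminus S_\ell$ let $R_x$ be the universal lifting ring at $\tilde x$. For $x\in S_\ell$ let $R_x$ be the crystalline lifting ring of weight $a$. It is reduced, $\OO$-flat and equidimensional, with regular generic fiber \cite{Ki}. Let $R_\sigma$ be the corresponding quotient of $R^{univ}$.

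\begin{prop}\label{patch}
There are a power series ring $R'$ over $\widehat\bigotimes_{x\in T\setminus\Sigma}R_x$, a power series ring $S$ over $\OO$ with augmentation ideal $\fa$, a local map $S\to R_\infty=R\,\widehat\otimes R'$, and a compatible smooth $R_\infty[G_\Sigma]$-module $M$, such that:
\begin{itemize}
\item $\dim R_\infty=\dim S$, and $R_\infty/\fa$ surjects onto $R_\sigma$, compatibly with the maps from the $R_x$;
\item $M/\fa M\simeq H(\sigma)$ as $R_\infty[G_\Sigma]$-modules;
\item each $M^J$ is finite projective over $S[U_\Sigma/J]$.
\end{itemize}
\end{prop}

\begin{proof}
At a fixed level $J$ this is the construction in the proof of \cite[Theorem 6.8]{Th}, with the correction in \cite[\S7]{Th2}. It produces a finite free $S$-module $M^J$. The Taylor--Wiles sets do not depend on $J$, and the projectors at the auxiliary places commute with $G_\Sigma$. Take the limit along an ultrafilter, as in \cite[\S9]{Sc}. It is then functorial for change of $J$ and for the Hecke operators at $\Sigma$, and we put $M=\varinjlim M^J$. Compatibility holds at each auxiliary level, hence in the limit. Finally, $M^J$ is $S$-free and $M^J/\fa$ is projective over $\OO[U_\Sigma/J]$. So $M^J$ is projective over $S[U_\Sigma/J]$.
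\end{proof}

Choose a Noether normalization $\OO[[t_1,\dots,t_b]]\subset R'$, and put $A=R[[t_1,\dots,t_b]]$. This is the setting of 2.3. The module $N=\Wh(M)$ is MCM, and $N/\fa N=X(\sigma)$. So the support of $N$ is a union of components $V(\p)\times C$ of $\Spec R_\infty$, where $C$ is a component of $\Spec R'$. For given $\p$, let $\mathcal S(\p)$ be the set of those $C$ which occur.

An automorphic point is a regular point of each $\Spec R_x[1/\ell]$, by genericity \cite[Lemma 1.3.2]{BGGT}. It is therefore a regular point of $\Spec R_\infty$, and lies on only one component.

\section{Modularity lifting at arbitrary level}

\subsection{Ihara's lemma for $\Un_n$}

\begin{thm}\label{iharathm}
Conjecture \ref{ihara} holds for $G=\Un_n$, and levels equal to $G(\OO_{F_x^+})$ outside $T$, if $\bar r=\bar r_\m$ satisfies parts (a) and (c) of Hypothesis \ref{tw}.
\end{thm}

\begin{proof}
Suppose $\pi\subset S(U^v,k)_\m$ is irreducible and not generic. Enlarge $T$ so that it contains a place $u\notin S_\ell\cup\{v\}$. Put $m=n+1$ and $\bG=\Un_m\supset G$.

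\emph{Step 1: auxiliary places.} Call a split place $w\notin T$ \emph{good} if its residue characteristic $p$ exceeds $2m^2$, and $\Frob_{\tilde w}$ is conjugate to $\gamma$ in the image of $(\bar r,\bar\epsilon)$. Fix a good place $w_0$, and an inertia group $I_0\subset\Gamma_F$ at $\tilde w_0$. Let $F_1=F,F_2,\dots,F_s$ be the finitely many subfields of $\bar F$ which have degree at most $m$ over $F$, are unramified outside $T\cup\{w_0\}$, and satisfy $\Gamma_F=I_0\Gamma_{F_i}$. Each $\Gamma_{F_i}$ meets $I_0\gamma$, and $(\bar r,\bar\epsilon)$ is trivial on $I_0$. By Chebotarev we may choose further distinct good places $w_1,\dots,w_s$ such that $\Gamma_{F_i}$ contains a decomposition group at $\tilde w_i$. Put $W=\{w_0,\dots,w_s\}$.

At each $\tilde w_i$ we choose an irreducible parameter $\bar\rho_i=\Ind\chi$. Here $\chi:E^\times\to\mu_p(k)$ is trivial on $1+\p_E^2$, and $E/F_{\tilde w_i}$ has degree $m$.
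\begin{itemize}
\item For $i=0$, take $E$ totally ramified and $\chi$ nontrivial on $1+\p_E$. Wild inertia then acts by $m$ distinct characters, which inertia permutes transitively. So $\bar\rho_0$ is irreducible on inertia.
\item For $i>0$, take $E$ unramified and $\chi(1+\varpi x)=\psi(\tr_{k_E/\F_p}(c\bar x))$, where $\psi\neq1$ and $c$ generates a normal basis of the residue extension. The conjugates of $\chi$ on $1+\p_E$ are linearly independent over $\F_p$. So $\bar\rho_i$ maps inertia onto the full diagonal group $\mu_p^m$.
\end{itemize}
Let $e_i$ be the block of the supercuspidal representation with parameter $\bar\rho_i$.

\emph{Step 2: a Poincar\'e series.} Put $\Omega=\{v\}\cup W$. By admissibility, $S(U^\Omega,k)_\m$ contains an irreducible representation $\pi\otimes\bigotimes_i\pi_i$ of $G(F_\Omega^+)$. By local-global compatibility and (L1), $\pi_i$ is a constituent of the unramified principal series attached to $\bar r(\Frob_{\tilde w_i})$. By (c), that principal series is irreducible \cite[III.1]{Vi}. So $\pi_i$ is generic. Lemma \ref{branch} now provides a nonzero vector
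$$\varphi\in\II(\pi)\otimes{\bigotimes}_i\,e_i\II(\pi_i),$$
and an element $z\in\mathcal Z$ of the Bernstein center at $v$ with $z\varphi=0$.

Choose a level $\bU^\Omega$ for $\bG$, equal to $\bG(\OO_{F_x^+})$ outside $T\cup W$, whose intersection with $G$ lies in $U^\Omega$. Define a function on $\bG(\A^\infty_{F^+})$ by
$$\Phi(gh\kappa)=\varphi(g)(h),\qquad g\in\bG(F^+_\Omega),\ h\in G(\A_{F^+}^{\infty,\Omega}),\ \kappa\in\bU^\Omega,$$
and by zero elsewhere. It is nonzero, left $G(F^+)$-invariant, and compactly supported modulo $G(F^+)$. As $\bG(F^+)$ is discrete in $\bG(\A^\infty_{F^+})$, the sum
$$P\Phi(g)=\sum_{\delta\in G(F^+)\backslash\bG(F^+)}\Phi(\delta g)$$
is finite. The maps $\varphi\mapsto\Phi\mapsto P\Phi$ are $\bG(F_\Omega^+)$-equivariant. So is multiplication of $\Phi$ by a function on $G(F_x^+)\backslash\bG(F_x^+)$, for $x\notin\Omega$.

Pick $g$ with $\Phi(g)\neq0$. Multiply $\Phi$ by the characteristic function of $G(F_u^+)g_u\bU_u'$, where $\bU_u'$ is compact open. If $\bU'_u$ is small enough, only the trivial coset contributes to $P\Phi(g)$. Thus we may assume $P\Phi\neq0$.

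Let $\bU$ be a level fixing $\Phi$, unchanged outside $T\cup W$, with $\bU_u$ of pro-order prime to $\ell$. Let $\MM$ be a maximal ideal of the Hecke algebra of $\bG$ at which $P\Phi$ has a nonzero component. Let $\bar s:\Gamma_F\to\GL_m(k)$ be its Galois representation. It is unramified outside $T\cup W$. Since $P\Phi$ lies in the blocks $e_i$, the restriction of $\bar s$ at $\tilde w_i$ is an unramified twist of $\bar\rho_i$. In particular $\bar s|_{I_0}$ is irreducible.

Moreover, $\bar s$ is primitive. Indeed, suppose $\Gamma_F$ permutes the summands of a decomposition of $k^m$. The group $I_0$ permutes them transitively. For $i>0$, the inertia groups at both places above $w_i$ act through $p$-groups with $p>m$, so they fix each summand. The stabilizer of a summand is therefore some $\Gamma_{F_i}$. This contains a decomposition group at $\tilde w_i$, which acts irreducibly. So there is only one summand.

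\emph{Step 3: Taylor--Wiles elements.} Let $\nu\geq1$ and $\Gamma_\nu=\Gamma_{F(\zeta_{\ell^\nu})}$. We claim:

\medskip

\noindent $(*)$ \emph{For each nonzero class $\phi\in H^1(\Gamma_{F^+},\ad\bar s(1))$ there is a $g\in\Gamma_\nu$ such that $\bar s(g)$ has distinct eigenvalues, and $\tr(e_\alpha\phi(g))\neq0$ for \emph{all} the eigenprojections $e_\alpha$ of $\bar s(g)$.}

\medskip

Since $I_0\subset\Gamma_\nu$, the $\Gamma_\nu$-invariants of $\ad\bar s(1)$ are the scalars. The abelian group $\Gal(F(\zeta_{\ell^\nu})/F^+)$ acts on them by a nontrivial character, because $\zeta_\ell\notin F$. So $\phi|_{\Gamma_\nu}\neq0$, and
$$\rho=(1+\varepsilon\phi)\bar s:\Gamma_\nu\longrightarrow\GL_m(k[\varepsilon])$$
is a nontrivial deformation. By Carayol's theorem \cite{Car}, $\tr\rho(g_0)\notin k$ for some $g_0\in\Gamma_\nu$.

Let $p$ be the residue characteristic of $w_1$. Each wild inertia group above $\tilde w_1$ lies in $\Gamma_\nu$. Its image under $\rho$ is $\{\sum t_j\mathsf e_j:t_j\in\mu_p\}$, for $m$ orthogonal idempotents $\mathsf e_j$. Letting the $t_j$ range over $k^\times$, we get a torus in $\GL_m(k[\varepsilon])$, viewed as an algebraic group over $k$. All these tori generate a closed connected subgroup $\mathcal G$, and $\mathcal G=T_1\cdots T_r$ for finitely many of them \cite[2.2.7]{Sp}.

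The image of $\mathcal G$ in $\GL_m$ contains a maximal torus and is normalized by $\bar s(\Gamma_F)$. Its action on $k^m$ is thus semisimple and multiplicity free, hence irreducible by primitivity. A connected irreducible subgroup of $\GL_m$ containing a maximal torus is all of $\GL_m$. So $\mathcal G\to\GL_m$ is onto. Its kernel $\mathcal K$ lies in a vector group, so $\pi_0(\mathcal K)$ is an $\ell$-group.

On the irreducible variety $Y=\mathcal G\rho(g_0)$, write the characteristic polynomial as $f_0(X)+\varepsilon f_1(X)$. Then $\deg f_1<m$, and $f_1\neq0$ by the choice of $g_0$. The Galois group of $f_0$ over $k(\GL_m)$ is $S_m$. Factor $Y\to\GL_m$ through $Y/\mathcal K^0$. The first map has connected fibers, and the second is a $\pi_0(\mathcal K)$-cover, up to a purely inseparable map. So the Galois group of $f_0$ over $k(Y)$ is a normal subgroup of $S_m$ of $\ell$-power index. As $\ell$ is odd, it is $S_m$. Hence $f_0$ is separable and irreducible over $k(Y)$, and
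$$D=\mathrm{disc}(f_0)\prod_{f_0(\alpha)=0}f_1(\alpha)$$
is a nonzero function on $Y$. It is a polynomial of degree less than $2m^2$ in the matrix entries. Its pullback to $T_1\times\dots\times T_r$ therefore has degree less than $p$ in each variable, and cannot vanish on all of $\mu_p^{mr}$. So $D(\rho(g))\neq0$ for some $g\in\Gamma_\nu$. The eigenvalue of $\rho(g)$ lifting $\alpha$ is
$$\alpha\big(1+\varepsilon\tr(e_\alpha\phi(g))\big)=\alpha-\varepsilon f_1(\alpha)/f_0'(\alpha).$$
This proves $(*)$.

\emph{Step 4: lifting the Poincar\'e series.} Let $Q$ be a finite set of split places $y\notin T\cup W$, such that $q_y\equiv1\bmod\ell^\nu$ and $\bar s(\Frob_{\tilde y})$ has distinct eigenvalues. Let $\bU_0(y)\subset\bU_y$ consist of the matrices whose last row is $(0,\dots,0,*)$ modulo $\tilde y$. Let $\bU_1(y)$ be the kernel of its map to the maximal $\ell$-quotient $\Delta_y$ of $k(y)^\times$.

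We recall the following from the proofs of \cite[Theorem 3.5.1]{CHT} and \cite[Theorem 6.8]{Th}. The space $S(\bU_0(Q),\OO)_\MM$ is a direct sum of generalized eigenspaces for Hecke operators at $Q$, indexed by the choices $\alpha=(\alpha_y)$ of a Frobenius eigenvalue at each $y$. Each summand is isomorphic to $S(\bU,\OO)_\MM$. The corresponding localization $S(\bU_1(Q),\OO)_{\MM,\alpha}$ is free over $\OO[\Delta_Q]$, and the trace identifies its coinvariants with that summand. Adding $(y,\alpha_y)$ to the deformation problem replaces the dual Selmer group by the kernel of $\phi\mapsto\tr(e_{\alpha_y}\phi(\Frob_{\tilde y}))$.

For $i=0,1$, let $\Phi_{Q,i}$ be $\Phi$ times the characteristic functions of $G(F_y^+)\bU_i(y)$, for $y\in Q$. Put $f_{Q,i}=P\Phi_{Q,i}$. These forms are killed by $z$. The key point is that $G(F_y^+)\cap\bU_y\subset\bU_1(y)$. It implies that $G(F_y^+)\bU_y$ is the disjoint union of the sets $G(F_y^+)\bU_i(y)\kappa$, for $\kappa\in\bU_i(y)\backslash\bU_y$. Hence the trace maps send $f_{Q,1}$ to $f_{Q,0}$, and $f_{Q\cup\{y\},0}$ to $f_{Q,0}$.

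We build $(Q,\alpha)$ one place at a time, keeping the $(\MM,\alpha)$-component of $f_{Q,0}$ nonzero. Start with $Q=\varnothing$. If the dual Selmer group contains some $\phi\neq0$, choose $y$ by $(*)$ and Chebotarev. By the trace relation, $f_{Q\cup\{y\},0}$ has a nonzero component at $(\alpha,\alpha_y)$ for some $\alpha_y$. By $(*)$, this $\alpha_y$ lowers the dimension of the dual Selmer group by one, whichever eigenvalue it is. For each $\nu$ we end with a set $Q_\nu$, of size independent of $\nu$, whose dual Selmer group is zero. We also have an element of $S(\bU_1(Q_\nu),k)_{\MM,\alpha}$ which is killed by $z$ and has nonzero image in the $\Delta_{Q_\nu}$-coinvariants.

\emph{Step 5: patching.} Patch the modules $S(\bU_1(Q_\nu),\OO)_{\MM,\alpha}$ together with these elements. Away from $\ell$ use the universal lifting rings. At $\ell$ use Kisin's rings \cite{Ki} of lifts of weight zero which become semistable over a fixed extension, chosen large in terms of $\bU_{S_\ell}$. Since the dual Selmer groups vanish, we obtain $S\to R_\infty$ with $\dim R_\infty=\dim S$, and an $R_\infty$-module $M_\infty$ which is finite free over $S$. We also obtain a nonzero element of $M_\infty/\lambda$ killed by the image of $z$ in $R_v/\lambda$, where $R_v$ is the lifting ring of $\bar s$ at $\tilde v$.

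But $M_\infty/\lambda$ is MCM over $R_\infty/\lambda$, which is flat over $R_v/\lambda$. So its associated primes contract to minimal primes of $R_v/\lambda$. By Lemma \ref{branch}(3), $z$ acts injectively on it. This is a contradiction.
\end{proof}

From now on the assumptions of Theorem \ref{main} are in force. Thus Conjecture \ref{ihara} holds at the places of $\Sigma$, for both $\m$ and $\m^\vee$.

\begin{lem}\label{gen}
For every $\sigma$, the module $H(\sigma)$ has no nonzero degenerate submodule or quotient. Hence $\beta_\sigma:\VV\otimes_RX(\sigma)\to H(\sigma)$ is defined and surjective, and Theorem \ref{free} applies to the module $M$ of Proposition \ref{patch}.
\end{lem}

\begin{proof}
Suppose $\lambda\sigma=0$. Then $H(\sigma)$ embeds in $S(U'^{\Sigma},k)_\m\otimes\sigma$, for a level $U'$ acting trivially on $\sigma$. So each factor of an irreducible submodule $\otimes_v\pi_v$ is generic. By Petersson duality the same holds for irreducible quotients. For general $\sigma$, use the filtration by the $H(\lambda^i\sigma)$ for submodules, and Nakayama's lemma for quotients. Finally, $M/\m_SM=H(\sigma/\lambda)$.
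\end{proof}

\subsection{Changing the components away from $\ell$}

Call a minimal prime $\p\subset R$ \emph{unipotent} if, over $R/\p$, inertia acts unipotently at every $v\in\Sigma$. A characteristic zero point with unipotent inertia lies only on unipotent components, since the eigenvalues of inertia are constant on components.

\begin{lem}\label{unip}
In the situation of 3.4, suppose that for each $v\in\Sigma$, $\bar r$ is trivial at $\tilde v$ and $q_v\equiv1\bmod\ell^n$. Then $\mathcal S(\p)=\mathcal S(I)$ for every unipotent $\p$.
\end{lem}

\begin{proof}
Here $R/I$ classifies unramified lifts. We first show that the summand $N_1$ of Theorem \ref{free} vanishes at the unipotent primes. It vanishes at $I$ by construction.

For each $v$ choose $n$ distinct characters of $k(v)^\times$ of $\ell$-power order. They define a character $\chi$ of the Iwahori subgroup of $U_\Sigma$. Let $\tau_\chi$ and $\tau_1$ be the inductions of $\chi$ and $1$ to $U_\Sigma$. They are congruent modulo $\lambda$. Since $M_1$ is a summand of $M$, property (i) gives
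$$M_1(\tau_1)/\lambda\simeq M_1(\tau_\chi)/\lambda.$$
Both $M_1(\tau_1)$ and $M_1(\tau_\chi)$ are MCM over $A$. The first is supported on exactly those unipotent components where $N_1\neq0$. The second is supported on the locus $C_\chi$ where inertia has the characteristic polynomial prescribed by $\chi$.

We use three facts from \cite[Proposition 3.1]{Ta} and \cite[\S3]{Th}. The locus $C_\chi$ is a single component of $\Spec R$. Its special fiber is, as a set, that of the union of the unipotent components. The prime $(I,\lambda)$ contains no unipotent prime other than $I$.

If $M_1(\tau_1)\neq0$, then $M_1(\tau_\chi)\neq0$, so it is supported on all of $C_\chi$. Both modules are then nonzero at $(I,\lambda)A$. It follows that $N_1$ is nonzero at $IA$, a contradiction.

Let $N^u$ be the image of $N$ in the product of the $N_{\p A}$, for $\p$ unipotent. It is an $R_\infty$-module. By what we just proved, $N^u/\p N^u$ is free over $A/\p A$ for each unipotent $\p$, with generic fiber $N_{\p A}$. Its support in $\Spec R_\infty$ is thus the union of the $V(\p)\times C$, for $C\in\mathcal S(\p)$. So if $\xi:R\to\OO$ kills $\p$, the support of $N^u\otimes_{R,\xi}\OO$ in $\Spec R'$ is the union of the $C\in\mathcal S(\p)$. It is therefore enough to find a $\xi$ which kills both $\p$ and $I$.

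We may work at one place, and enlarge $K$. Take an $\OO$-point $\rho$ of $V(\p)$ lying on no other component. Since inertia is unipotent, $\rho$ is upper triangular in some basis of $\OO^n$. In this basis, multiply the $(i,j)$ entry by $t^{j-i}$. This gives a homomorphism from $R$ to the $\lambda$-adic completion of $\OO[t]$. Its kernel is a prime contained in that of $\rho$, so it contains $\p$. Setting $t=0$ gives an unramified point of $V(\p)$.
\end{proof}

\begin{thm}\label{level}
Let $\bar r$ satisfy Hypothesis \ref{tw}. Let $r_1$ be an automorphic lift, unramified outside $T$ and crystalline at $S_\ell$. For $x\in S_\ell$, let $C_x$ be the component of the crystalline lifting ring containing $r_1$. For $x\in T\setminus S_\ell$, let $C_x$ be any component of $\Spec R_x$. Then $\bar r$ has an automorphic lift which is unramified outside $T$ and lies on every $C_x$.
\end{thm}

\begin{proof}
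By \cite[Lemma 4.1.2]{CHT} there is a solvable totally real extension $E^+/F^+$, with $E=E^+F$, such that:
\begin{itemize}
\item the places in $S_\ell$ split completely, and $(\bar r,\bar\epsilon)$ has the same image on $\Gamma_E$ as on $\Gamma_F$;
\item at each place above $T\setminus S_\ell$, $\bar r$ is trivial, $q\equiv1\bmod\ell^n$, and all characteristic zero points of $R_x$ become unipotent on inertia.
\end{itemize}
We apply 3.4 to the group $\Un_n$ over $E^+$, for which Lemma \ref{gen} is unconditional. Take for $\Sigma$ the places above $T\setminus S_\ell$, and $\sigma=\xi_a$. To make the level small, add to $T$ a split place $u$ with $U_u$ of pro-order prime to $\ell$.

By base change and descent to $\Un_n$, the point $r_1|_{\Gamma_E}$ lies in the support of $N$. It lies on $V(\p)\times C$, where $\p$ is unipotent, and $C$ is given by the $C_x$ above $\ell$ and the unramified component at $u$. By Lemma \ref{unip}, $C\in\mathcal S(\p')$ for all unipotent $\p'$.

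Let $R_E$ be the global deformation ring over $E$ defined by $C$ and by the union of the unipotent components. Its spectrum lies in the support of $N/\fa N=X(\sigma)$. So $R_E$ is finite over $\OO$, and its characteristic zero points are automorphic. Let $R_F$ be the deformation ring over $F$ defined by the $C_x$. It is finite over $R_E$, and has dimension at least one \cite[Lemma 1.2.3, Proposition 1.5.1]{BGGT}. So it has a characteristic zero point. This point is automorphic over $E$, and hence over $F$ by solvable descent \cite[Lemma 1.4]{BGHT}.
\end{proof}

Taylor's argument usually requires that distinct components at $\ell$ share no component modulo $\lambda$; see \cite{BCGNT}. Theorem \ref{free} allows us to do without this.

\subsection{The rank of $N$ is constant}

\begin{prop}\label{rank}
In the situation of 3.4, $\mu(\p)$ is independent of $\p$.
\end{prop}

\begin{proof}
Let $\mu(\p,C)$ be the generic rank of $N$ on $V(\p)\times C$. Then
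$$\mu(\p)={\sum}_C\,\mu(\p,C)\cdot\deg\big(C/\OO[[t_1,\dots,t_b]]\big).$$
So it is enough to show that $\mu(\p',C)=\mu(\p,C)$ for all $\p'$, whenever $C\in\mathcal S(\p)$.

Let $\xi$ be an automorphic point of $\Spec R_\sigma$ on $V(\p)\times C$, coming from a representation $\pi$ of $G$. Since $\xi$ is a regular point and $N$ is MCM, $N$ is free at $\xi$. As $\Wh(\pi_\Sigma)$ is a line, Hypothesis \ref{mult} gives
\begin{equation}\label{rk}
\mu(\p,C)=\dim X(\sigma)\otimes_{R_\sigma}\kappa(\xi)=\dim\Big(\sigma_{sm}\otimes\bigotimes_{x\in T\setminus\Sigma}\pi_x\Big)^{U_{T\setminus\Sigma}}.
\end{equation}

If $C\in\mathcal S(\p)$, such a point exists. Indeed, $V(\p)\times C$ is finite over $\Spec S$ and of the same dimension. So it has a point above the prime $\fa$, and this point lies in the support of $X(\sigma)[1/\ell]$. Theorem \ref{level} then gives an automorphic point $\xi'$ on $V(\p')\times C$.

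Let $x\in T\setminus(\Sigma\cup S_\ell)$. The points $\xi$ and $\xi'$ are regular points of the same component of $\Spec R_x$. So they have isomorphic restrictions to inertia, monodromy included \cite[Lemma 1.3.4]{BGGT}. In particular $\xi'$ is square-integrable at $S(B)$, and it comes from some $\pi'$ on $G$. If $x\in S(B)$, then $\pi_x'$ is an unramified twist of $\pi_x$. Otherwise the two are fully induced from essentially square-integrable representations which agree up to unramified twists. In both cases $\pi_x|_{U_x}\simeq\pi'_x|_{U_x}$. At $S_\ell$ both $\pi$ and $\pi'$ are unramified. So (\ref{rk}) gives the same number for $\xi$ and $\xi'$.
\end{proof}

\section{End of the proof of Theorem \ref{main}}

\subsection{Crystalline coefficients}

Let $\sigma$ be crystalline. We may assume $H(\sigma)\neq0$. By Theorem \ref{free} and Proposition \ref{rank}, $N$ is free over $A$, and $\VV\otimes_RN\simeq M$. Reducing modulo $\fa$, we find that $\beta_\sigma$ is an isomorphism.

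The Koszul complex of $N$ on the variables of $S$ is an $R$-flat resolution of $X(\sigma)$. Its tensor product with $\VV$ is the Koszul complex of $M$, which has no higher homology. So the higher Tor groups vanish.

\subsection{Arbitrary coefficients}

By Lemma \ref{gen}, $\beta_\sigma$ is a surjective natural transformation from a right exact functor of $\sigma$ to an exact one.

Let $\sigma''$ be simple. It is the tensor product of a Serre weight of $U_{S_\ell}$ and a smooth $k$-representation of the other factors. Every Serre weight is a quotient of a lattice $\xi_a$. So there is an exact sequence
\begin{equation}\label{res}
0\longrightarrow\sigma'\longrightarrow\sigma\longrightarrow\sigma''\longrightarrow0
\end{equation}
with $\sigma$ crystalline. Since $\beta_\sigma$ is bijective and $\beta_{\sigma'}$ is onto, $\beta_{\sigma''}$ is bijective. The snake lemma and induction on the length give bijectivity for all systems of finite length. For general $\sigma$, the reduction of $\beta_\sigma$ modulo $\lambda^i$ is $\beta_{\sigma/\lambda^i}$. The $J$-invariants of source and target are finite over $\OO$, so $\beta_\sigma$ is bijective.

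Write $\mathcal T_i(\sigma)=\Tor_i^R(\VV,X(\sigma))$, for $i\geq1$. If $\mathcal T_i$ vanishes on simple systems, it vanishes on all systems. This is clear in finite length. For $\OO$-free $\sigma$ it follows from $\mathcal T_i(\sigma)/\lambda\hookrightarrow\mathcal T_i(\sigma/\lambda)$ and Nakayama's lemma, and a general $\sigma$ is an extension of the two kinds. We now know that $\sigma\mapsto\VV\otimes_RX(\sigma)$ is exact. So (\ref{res}) and 5.1 give $\mathcal T_1(\sigma'')=0$ and $\mathcal T_{i+1}(\sigma'')\simeq\mathcal T_i(\sigma')$. Induction on $i$ finishes the proof. \qed

\section{Hecke algebras, eigenspaces and completed homology}

We keep the assumptions of Theorem \ref{main}. First we return to the weights and types of \cite{So}, but with no condition at $\Sigma$.

\begin{cor}
Suppose $\ell$ is unramified in $F$, $T=\Sigma\cup S_\ell\cup S(B)$, and $U$ is maximal. Let $\sigma=\xi_a\otimes\bigotimes_{x\in S(B)}\rho_x$, where $0\leq a_{\tau,i}<\ell-n$ and the types $\rho_x$ are as in \cite[4.2]{So}. Assume $H=H(\sigma)\neq0$. Let $\T$ be the Hecke algebra acting faithfully on $H$, and $r_\m$ the Galois representation over $\T$. Let $R_\Sigma^{univ}$ classify the deformations which are Fontaine--Laffaille at $S_\ell$, discrete series at $S(B)$, and unrestricted at $\Sigma$. Then $R_\Sigma^{univ}=\T$ is a complete intersection, and
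$$
\VV\otimes_R\T\simeq{\bigotimes}_{v\in\Sigma}\tilde\pi(r_{\m,\tilde v})\simeq\tilde\pi(\{r_{\m,\tilde v}\}_{v\in\Sigma}),\qquad H\simeq\tilde\pi(\{r_{\m,\tilde v}\}_{v\in\Sigma})^{\oplus d}.
$$
Here $d=\prod_{x\in S(B)}\dim_K\End_{U_x}(\rho_x[1/\ell])$.
\end{cor}

Thus $d=1$ for $G=\Un_n$. Also $d=1$ when each $\rho_x|_{U_x}$ is irreducible, which is what is used in \cite[4.3]{So}.

\begin{proof}
The Fontaine--Laffaille and discrete series lifting rings are power series rings, of the same dimension as the $R_x$. The Galois representations over the Hecke algebras factor through them \cite[2.4.1, 2.4.5, 3.4.4]{CHT}. So we may patch with these components in place of the $R_x$, and take $A=R_\infty$. Then $N$ is free over $R_\infty$. Its rank is $d$ by (\ref{rk}), since $\pi_x$ is an unramified twist of $\rho_x^\vee$ for $x\in S(B)$. So $X(\sigma)$ is free over $R_\infty/\fa$, and the surjections $R_\infty/\fa\to R^{univ}_\Sigma\to\T$ are isomorphisms. The variables of $S$ form a regular sequence on the complete intersection $R_\infty$, so $\T$ is a complete intersection. Theorem \ref{main} gives $H\simeq(\VV\otimes_R\T)^d$.

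It follows that $\VV\otimes_R\T$ is $\OO$-torsion-free, hence $\T$-torsion-free, and that its generic fibers are the representations $\pi_\Sigma$. Its reduction modulo $\m$ has exactly one generic constituent and no nonzero degenerate quotient. These properties characterize $\tilde\pi(\{r_{\m,\tilde v}\})$ \cite[Theorem 6.2.1]{EH}. By Lemma \ref{eval}, each $\tilde\pi(r_{\m,\tilde v})$ is a quotient of $\VV_v\otimes_{R_v}\T$. With \cite[Proposition 6.2.4]{EH} we get surjections
$$\VV\otimes_R\T\twoheadrightarrow{\bigotimes}_v\tilde\pi(r_{\m,\tilde v})\twoheadrightarrow\tilde\pi(\{r_{\m,\tilde v}\})\simeq\VV\otimes_R\T.$$
A surjective endomorphism of an admissible module is bijective, so both maps are isomorphisms.
\end{proof}

For general $\sigma$ we make no claim that $X(\sigma)$ is free over the Hecke algebra. The eigenspaces are nevertheless determined.

\begin{cor}
For any $\sigma$, put $d(\sigma)=\dim_kX(\sigma)/\m X(\sigma)$. Then
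$$H(\sigma)/\m H(\sigma)\simeq\Big({\bigotimes}_{v\in\Sigma}\VV_v\otimes_{R_v}k\Big)^{\oplus d(\sigma)}.$$
If $\lambda\sigma=0$, the eigenspace $S(U^\Sigma,\sigma^\vee)[\m^\vee]$ is the smooth dual of this representation. Up to the multiplicity $d(\sigma)$, it depends only on the restrictions $\bar r|_{\Gamma_{F_{\tilde v}}}$, $v\in\Sigma$.
\end{cor}

\begin{proof}
Reduce Theorem \ref{main} modulo $\m$. The ring $R$ acts on $X(\sigma)/\m X(\sigma)$ through $k$. The second assertion is Petersson duality.
\end{proof}

Finally, let $\sigma$ run over the group rings $\OO[U_{S_\ell}/U']$, with $U'$ open and normal. Then $\hat H=\varinjlim_J\varprojlim_\sigma H(\sigma)^J$ is the $\m$-part of completed homology, with infinite level at $\Sigma$. Put $\hat X=\Wh(\hat H)=\varprojlim_\sigma X(\sigma)$.

\begin{cor}
There is an isomorphism $\hat H\simeq\VV\otimes_R\hat X$, equivariant for $R^{univ}$, $G(F_\Sigma^+)$ and $G(F^+\otimes_\Q\Q_\ell)$. For any point $\xi:R^{univ}\to\OO$, classical or not,
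$$\hat H\otimes_\xi\OO\simeq\Big({\bigotimes}_{v\in\Sigma}\VV_v\otimes_{R_v,\xi}\OO\Big)\otimes_\OO(\hat X\otimes_\xi\OO).$$
\end{cor}

\begin{proof}
Each $\VV^J$ is finitely presented over $R$, and inverse limits of finitely generated $\OO$-modules are exact. So we may pass to the limit in Theorem \ref{main}. The limit is the evaluation map of $\hat H$, which commutes with the other actions by naturality.
\end{proof}

\end{document}
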